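\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\spec}{\mathbf{sp}}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Nat}{Nat}
\DeclareMathOperator{\Lin}{Lin}
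\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\TAQ}{TAQ}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\title[The Bousfield-Kuhn functor of an $H$-space]{The Bousfield-Kuhn functor and the cochains of an $H$-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Behrens-Rezk comparison map, from the Bousfield-Kuhn functor of a space to the topological Andr\'e-Quillen cohomology of its cochains, is an equivalence for every connected finite $H$-space. This holds at all primes and all heights $h$, both $T(h)$-locally and $K(h)$-locally. If the cohomology is taken continuously, it holds for every connected $H$-space. We deduce the same result for a large class of homogeneous spaces, which contains the spheres. We also show that at the prime $2$ it fails, at each height, for some simply connected compact homogeneous space.
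\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The work of Quillen \cite{Quillen} and Sullivan \cite{Sullivan} recovers the rational homotopy groups of a simply connected space $X$ of finite type from its cochains: they are dual to the derived indecomposables of a commutative model for the cochain algebra. The oldest instance of this concerns $H$-spaces. Their rational cohomology is a free graded commutative algebra, so nothing needs to be derived, and one obtains the Cartan-Serre isomorphism between $\pi_*(X) \otimes \QQ$ and the primitives of $H_*(X;\QQ)$. In this paper we prove the $v_h$-periodic counterpart of that theorem.

Fix a prime $p$ and a height $h \ge 1$. Write $K = K(h)$ for Morava $K$-theory, and $T = T(h)$ for the telescope of a $v_h$-self map of a type $h$ complex. The $v_h$-periodic homotopy groups of a pointed space $X$ are encoded in a $T$-local spectrum $\Phi(X)$, the value of the Bousfield-Kuhn functor \cite{Bousfield}, \cite{Kuhn}. We write $\Phi_K(X)$ for its $K$-localization. For $h \ge 2$ the two localizations differ \cite{BHLS}. Behrens and Rezk \cite{BR} constructed a comparison map
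\begin{equation}\label{eq:BR}
\Phi_K(X) \rightarrow \TAQ_{S_K}(S_K^{X_+})
\end{equation}
to the topological Andr\'e-Quillen cohomology of the $K$-local cochains, and proved that it is an equivalence when $X$ is an odd sphere.

This raised the question of which other spaces have this property. For a finite complex, (\ref{eq:BR}) is an equivalence exactly when the Goodwillie tower of $\Phi_K$ converges at $X$ \cite[Cor.~7.15]{HeutsHandbook}, and such spaces are called $\Phi_{K(h)}$-good. Even spheres, the groups $SU(n)$ and $Sp(n)$, and finite products of these are $\Phi_{K(h)}$-good \cite[Sec.~8]{BRsurvey}. Heuts \cite{Heuts} developed a telescopic form of the theory, and added the free spectral Lie algebras on one cell to the examples. Wedges of spheres are not $\Phi_{K(h)}$-good, and at height $1$ Moore spaces give further counterexamples \cite{BrantnerHeuts}, \cite{LangsetmoStanley}.

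The closest earlier result to ours is due to Kjaer \cite{Kjaer}, with a second proof by van Nigtevecht \cite{vanNigtevecht}. For $h = 1$ and $p$ odd, it says that (\ref{eq:BR}) is an equivalence for simply connected finite $H$-spaces with associative rational homology. Both proofs rest on Bousfield's calculation \cite{BousfieldH} of $\Phi(X)$ from the $K$-theory of $X$, which in this case is an exterior algebra.

We remove the restrictions on the height, the prime and the $H$-space, and we work telescopically. For a finite complex $X$ and a $T$-local spectrum $W$, let $\TAQ(X;W)$ be the topological Andr\'e-Quillen cohomology of $S_T^{X_+}$ with coefficients in $W$. For a general space $Z$, define the continuous cohomology $\TAQ^c(Z;W)$ to be the colimit of $\TAQ(X;W)$ over the finite subcomplexes $X$ of $Z$. Our main theorem (Theorem~\ref{thm:main}) is that the comparison map
$$ c_W: W \otimes \Phi(Z) \rightarrow \TAQ^c(Z;W) $$
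\emph{is an equivalence for every connected $H$-space $Z$ and every $W$.} When $Z$ is finite and $W = S_K$, this map is (\ref{eq:BR}). In particular, every connected finite $H$-space, and so every compact connected Lie group, is $\Phi_{K(h)}$-good, and its Bousfield-Kuhn spectrum is $T$-locally dualizable (Corollary~\ref{cor:finite}). Applied to loop spaces, the theorem expresses $\Phi(Y)$ in terms of cochains for every pointed space $Y$ (Corollary~\ref{cor:loops}).

We then consider a homogeneous space $G/H$ of compact connected Lie groups. The comparison map for $G/H$ is an equivalence at all heights if $H$ has no $p$-torsion, and at all large heights for any $H$ (Corollary~\ref{cor:homogeneous}). The odd spheres $U(k+1)/U(k)$ are a special case. This gives a proof of the theorem of Behrens and Rezk which uses neither the calculations of Arone and Mahowald \cite{AroneMahowald} nor power operations in Morava $E$-theory.

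It is natural to hope that (\ref{eq:BR}) is an equivalence for all homogeneous spaces, or more generally for all simply connected finite complexes with $\Phi(X)$ dualizable. Both statements are false. At $p = 2$ there is, at every height, a simply connected compact homogeneous space for which $\Phi(X)$ is dualizable and (\ref{eq:BR}) is not an equivalence (Theorem~\ref{thm:counter}). The obstruction is the action of $K_*\Omega X$ on the periodic homotopy of $X$. We do not know whether this is the only further obstruction, so we do not obtain a classification of the $\Phi_{K(h)}$-good finite complexes (see Remark~\ref{rmk:open}).

The proof of the main theorem makes no calculation with a particular space. The fiber of $c_W$ is a functor which preserves products, and on which iterated suspension is nilpotent in a suitable sense. We show that any such functor vanishes on connected $H$-spaces. The Yoneda lemma reduces this to a statement about the groups $[X^s, \Omega Y]$, for $X$ a connected finite complex. Their nilpotence class is at most linear in $s$, so their derived length is at most logarithmic in $s$. This is too little to support a $v_h$-periodic class.

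Several ingredients have precedents. The passage from the spaces $\Map_*(X^s,Z)$ to a spectrum is the construction used by Schwede \cite{Schwede} to stabilize an algebraic theory. The retraction in the proof of Lemma~\ref{lem:R} comes from the work of Bousfield and Kuhn. Playing a self map against exponentially growing connectivity recalls the vanishing line argument of \cite{AroneMahowald}, and the use of Eilenberg-Moore fibrations in Section~\ref{sec:homogeneous} follows \cite[Sec.~8]{BRsurvey}. We also recall an announcement, by Brantner, Hahn, Heuts and Yuan, of work relating $v_h$-periodic loop spaces to $T$-local Hopf algebras. We have not seen a written account of it, and cannot say how far it overlaps with Theorem~\ref{thm:main}.

\subsection*{Organization of the paper.}$\quad$

Section~\ref{sec:recollections} collects the facts we need about $\Phi$ and $\TAQ$, and puts the comparison map in a convenient form.

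In Section~\ref{sec:gamma} we show that a $\Gamma$-group whose nilpotence class grows at most linearly gives rise to a $T$-acyclic spectrum.

In Section~\ref{sec:negligible} we introduce negligible functors and prove a vanishing theorem for them.

The main theorem is deduced in Section~\ref{sec:main}.

In Section~\ref{sec:homogeneous} we study fibrations and homogeneous spaces.

Section~\ref{sec:counter} contains the obstruction and the counterexamples.

\subsection*{Conventions.}$\quad$
\begin{itemize}
\item We work with $\infty$-categories. Thus $\Top_*$, $\Sp$ and $\Sp_T$ are the $\infty$-categories of pointed spaces, spectra and $T$-local spectra, and all limits and colimits are homotopy invariant. A finite complex is a space of the homotopy type of a finite CW complex.
\item The smash product is written $\wedge$, and its $T$-localization is written $\otimes$. We put $\Sigma^\infty_T X = (\Sigma^\infty X)_T$ and $Q = \Omega^\infty\Sigma^\infty$.
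\item $\Hom$ denotes a mapping spectrum, and $DU$ is the Spanier-Whitehead dual of a finite spectrum $U$.
\item A spectrum is $s$-connective if its homotopy groups vanish in degrees less than $s$.
\item A functor is reduced if it preserves the zero object, and finitary if it preserves filtered colimits.
\end{itemize}

\section{Recollections on the Bousfield-Kuhn functor and $\TAQ$}\label{sec:recollections}

\subsection*{Type $h$ complexes}

By the periodicity theorem \cite{HopkinsSmith}, there is a pointed finite complex $V$ of type $h$, with $p$-power torsion reduced homology, which has a $v_h$-self map
$$ v: \Sigma^d V \rightarrow V. $$
After replacing $v$ by an iterate, we may assume that $d > \dim V$. The map $v$ is a $T$-equivalence, and we may take $T = v^{-1}\Sigma^\infty V$. Smashing with any finite spectrum of type $h$ defines a functor $\Sp_T \rightarrow \Sp$ which is conservative and preserves colimits. We fix the type $h$ spectrum
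$$ U = DV \wedge DV. $$
Since localization at Morava $E$-theory is smashing, we have $S_K \otimes W \simeq W_K$ for every $T$-local spectrum $W$.

\subsection*{The Bousfield-Kuhn functor}

We use two properties of the functor $\Phi: \Top_* \rightarrow \Sp_T$ (see \cite{Kuhn}, and \cite[Sec.~2]{Heuts}).
\begin{itemize}
\item[($\Phi$1)] It preserves finite limits and filtered colimits. In particular, for a finite complex $P$ we have $\Phi\Map_*(P,Y) \simeq DP \wedge \Phi(Y)$.
\item[($\Phi$2)] There is a natural equivalence $\Phi(\Omega^\infty W) \simeq W_T$.
\end{itemize}
The map $Y \rightarrow QY$ therefore induces a natural transformation $\eta: \Phi \rightarrow \Sigma^\infty_T$. We define a functor $R$ by the fiber sequence
\begin{equation}\label{eq:R}
R(Y) \rightarrow \Phi(Y) \xrightarrow{\eta} \Sigma^\infty_T Y.
\end{equation}

\subsection*{Linearization and primitives}

Let $\Fin_*$ be the category of finite pointed sets. For $I \in \Fin_*$, let $\norm{I}$ be the number of elements other than the basepoint. For a pointed space $X$, put $X^I = \Map_*(I,X)$. This is a product of $\norm{I}$ copies of $X$.

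A reduced functor $M$ from $\Fin_*$ to a presentable stable $\infty$-category extends to a functor on pointed spaces which preserves sifted colimits. If $P$ is modeled by a levelwise finite pointed simplicial set $P_\bullet$, then $M(P) = \lvert M(P_\bullet) \rvert$. We define
$$ \Lin M = \colim_n \Sigma^{-n} M(S^n). $$
Dually, for a reduced functor $N: \Fin_*^{op} \rightarrow \Sp_T$ we put $N(P) = \Tot N(P_\bullet)$ and
$$ \Prim N = \lim_n \Sigma^n N(S^n). $$
Both constructions are exact, and $\Hom(\Lin M, W) \simeq \Prim \Hom(M,W)$. If $N$ takes wedges to products, then $N(S^n) \simeq \Sigma^{-n}N(S^0)$, and the projection
\begin{equation}\label{eq:additive}
\Prim N \rightarrow N(S^0)
\end{equation}
is an equivalence.

\subsection*{Topological Andr\'e-Quillen cohomology}

Let $X$ be a pointed finite complex. Then $S_T^{X_+}$ is an augmented commutative algebra in $\Sp_T$, with augmentation ideal $S_T^X$. We write $\LL(X)$ for its $T$-local topological Andr\'e-Quillen homology \cite{Basterra}, and put
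$$ \TAQ(X;W) = \Hom(\LL(X), W). $$
Topological Andr\'e-Quillen homology is a left adjoint, and it is computed by stabilization \cite{BasterraMcCarthy}:
$$ \LL(X) \simeq \colim_n \Omega^n (S^n \odot S_T^X). $$
Here $\odot$ is the tensoring of non-unital commutative algebras over pointed spaces. The K\"unneth equivalence gives $I \odot S_T^X \simeq S_T^{X^I}$ for $I \in \Fin_*$. Therefore
\begin{align}
\LL(X) & \simeq \Lin\,[\, I \mapsto S_T^{X^I} \,], \label{eq:L} \\
\TAQ(X;W) & \simeq \Prim\,[\, I \mapsto W \otimes \Sigma^\infty_T X^I \,]. \label{eq:TAQ}
\end{align}

Restriction identifies finitary functors on $\Top_*$ with functors on pointed finite complexes. We write $\TAQ^c(-;W)$ for the finitary functor to $\Sp_T$ which extends $\TAQ(-;W)$. Thus
$$ \TAQ^c(Z;W) = \colim_{X \subseteq Z} \TAQ(X;W), $$
where $X$ runs over the finite subcomplexes of a CW model for $Z$.

\subsection*{The comparison map}

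For finite $X$, the equivalences (\ref{eq:additive}) and (\ref{eq:TAQ}) give a natural map
$$ c_W: W \otimes \Phi(X) \simeq \Prim\,[\, I \mapsto W \otimes \Phi(X^I) \,] \xrightarrow{\eta} \TAQ(X;W). $$
Since $W \otimes \Phi$ is finitary, this extends to a map $c_W: W \otimes \Phi(Z) \rightarrow \TAQ^c(Z;W)$ for every pointed space $Z$.

We have $\Omega^n X \simeq \Tot X^{S^n_\bullet}$. By the naturality of $\eta$, the component of $c_W$ in the $n$th term of the limit (\ref{eq:TAQ}) is the composite
$$ W \otimes \Phi(X) \simeq \Sigma^n W \otimes \Phi(\Omega^n X) \xrightarrow{\eta} \Sigma^n W \otimes \Sigma^\infty_T \Omega^n X \rightarrow \Sigma^n \Tot (W \otimes \Sigma^\infty_T X^{S^n_\bullet}). $$
For $W = S_K$ this is the definition of the comparison map in \cite[Sec.~6]{BR}. So for finite $X$ the map $c_{S_K}$ is (\ref{eq:BR}).

\begin{defn}
A pointed space $Z$ is \emph{good} if $c_W: W \otimes \Phi(Z) \rightarrow \TAQ^c(Z;W)$ is an equivalence for every $T$-local spectrum $W$.
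\end{defn}

\begin{lem}\label{lem:dualizable}
If $X$ is a good finite complex, then $\LL(X)$ is dualizable in $\Sp_T$, with dual $\Phi(X)$, and (\ref{eq:BR}) is an equivalence.
\end{lem}

\begin{proof}
The map $c_{S_T}$ identifies $\Phi(X)$ with $\Hom(\LL(X),S_T)$. The map $c_W$ then becomes the canonical map
$$ W \otimes \Hom(\LL(X), S_T) \rightarrow \Hom(\LL(X), W). $$
An object for which this is always an equivalence is dualizable. The last claim is the case $W = S_K$.
\end{proof}

\section{Nilpotent $\Gamma$-groups}\label{sec:gamma}

\subsection*{The spectrum of a $\Gamma$-space}

By a $\Gamma$-space we mean a reduced functor $A: \Fin_* \rightarrow \Top_*$, with no further condition. A $\Gamma$-group is a reduced functor from $\Fin_*$ to discrete groups. We regard it as a discrete $\Gamma$-space. We put
$$ \spec(A) = \Lin(\Sigma^\infty A) \in \Sp. $$
This is the spectrum associated with the sequence of spaces $A(S^n) = \lvert A(S^n_\bullet) \rvert$, so that
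$$ \pi_t \,\spec(A) = \colim_n \pi_{t+n} A(S^n). $$

\begin{lem}\label{lem:exact}
\begin{enumerate}
\item The functor $\spec$ takes a short exact sequence of $\Gamma$-groups to a cofiber sequence.
\item For every $\Gamma$-space $A$ there is a cofiber sequence
$$ \Sigma\, \spec(\Omega^2 A) \rightarrow \spec(\Omega A) \rightarrow \spec(\pi_1 A), $$
whose first map is induced by the path-loop fibration of $\Omega A$.
\end{enumerate}
\end{lem}

\begin{proof}
Geometric realization preserves fiber sequences of simplicial spaces whose base is levelwise connected \cite[Thm.~B.4]{BousfieldFriedlander}. Hence $\spec$ preserves fiber sequences of $\Gamma$-spaces whose base takes connected values. In particular, $\Sigma\,\spec(\Omega B) \simeq \spec(B)$ if $B$ takes connected values. It follows that $\spec$ also preserves any sequence obtained by looping a fiber sequence of $\Gamma$-spaces, all three of which take connected values.

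A short exact sequence of $\Gamma$-groups is obtained in this way from the sequence of classifying spaces. This proves (1).

For (2), let $A_0 \subseteq A$ and $\Omega_0 A \subseteq \Omega A$ be the basepoint components, and let $\widetilde{A}_0$ be the universal cover of $A_0$. The sequence $\Omega_0 A \rightarrow \Omega A \rightarrow \pi_1 A$ is obtained by looping $\widetilde{A}_0 \rightarrow A_0 \rightarrow B\pi_1 A$. It therefore gives a cofiber sequence of spectra. Finally, $\spec(\Omega_0 A) \simeq \Sigma\,\spec(\Omega^2 A)$.
\end{proof}

\begin{lem}\label{lem:abelian}
If $N$ is an abelian $\Gamma$-group, then $\spec(N)$ admits the structure of an $H\ZZ$-module.
\end{lem}

\begin{proof}
Let $HN$ be the functor which takes $I$ to the Eilenberg-MacLane spectrum of $N(I)$. Then $HN(S^n)$ is an $n$-connective $H\ZZ$-module whose zeroth space is $N(S^n)$. So the counit $\Sigma^\infty N(S^n) \rightarrow HN(S^n)$ is an isomorphism on homotopy groups in degrees less than $2n-1$. Hence $\spec(N) \simeq \Lin(HN)$.
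\end{proof}

\begin{lem}\label{lem:connectivity}
Let $s \ge 0$. If $A(I)$ is contractible whenever $\norm{I} \le s$, then $\spec(A)$ is $s$-connective.
\end{lem}

\begin{proof}
Put $M = \Sigma^\infty A$, and model $S^n$ by $S^n_\bullet = \Delta^n/\partial\Delta^n$. If $\norm{I} = a$, then $M(I \wedge S^1)$ is the realization of the $a$-fold simplicial spectrum
$$ (q_1, \ldots, q_a) \mapsto M(S^1_{q_1} \vee \cdots \vee S^1_{q_a}). $$
This is levelwise connective. Since $\norm{S^1_q} = q$, it vanishes when $q_1 + \cdots + q_a \le s$. Filtering by total degree shows that $M(I \wedge S^1)$ is $(s+1)$-connective, for every $I$.

Now $M(S^n)$ is the realization of $[q] \mapsto M(S^{n-1}_q \wedge S^1)$, and this simplicial spectrum vanishes for $q < n-1$. Thus $M(S^n)$ is $(s+n)$-connective for all $n \ge 1$.
\end{proof}

\subsection*{An acyclicity criterion}

\begin{prop}\label{prop:acyclic}
Let $N$ be a $\Gamma$-group. Suppose there is an integer $m \ge 1$ such that each $N(I)$ is nilpotent of class at most $m\norm{I}$. Then $\spec(N)$ is $T$-acyclic.
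\end{prop}

\begin{proof}
Consider the derived series
$$ N^{(0)} = N, \qquad N^{(r+1)} = [N^{(r)}, N^{(r)}], $$
which is a series of $\Gamma$-groups. The group $N^{(r)}(I)$ lies in the $2^r$th term of the lower central series of $N(I)$. It is therefore trivial when $m\norm{I} < 2^r$. By Lemma~\ref{lem:connectivity},
\begin{equation}\label{eq:vanishing}
\pi_t (V \wedge \spec(N^{(r)})) = 0 \qquad \text{for } t < 2^r/m - 1.
\end{equation}

Since $d > \dim V$, the map $H\ZZ \wedge v$ is null as a map of $H\ZZ$-modules. So $v$ acts as zero on $\pi_*(V \wedge M)$ for every $H\ZZ$-module $M$. By Lemmas~\ref{lem:exact} and \ref{lem:abelian}, the cofiber of $\spec(N^{(r+1)}) \rightarrow \spec(N^{(r)})$ is such a module. Hence for every class $y \in \pi_*(V \wedge \spec(N^{(r)}))$, the class $vy$ lifts to $V \wedge \spec(N^{(r+1)})$.

Let $x \in \pi_t(V \wedge \spec(N))$. By induction, $v^r x$ lifts to $\pi_{t+dr}(V \wedge \spec(N^{(r)}))$. For large $r$ this group is zero, by (\ref{eq:vanishing}). Thus
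$$ T_*\,\spec(N) = v^{-1}\pi_*(V \wedge \spec(N)) = 0. \qedhere $$
\end{proof}

The $\Gamma$-groups we need come from a theorem of G.~W.~Whitehead \cite[Sec.~X.3]{Whitehead}. We recall the short proof.

\begin{lem}\label{lem:whitehead}
If $P$ is a connected pointed CW complex of dimension at most $m$, then the group $[P, \Omega Y]$ is nilpotent of class at most $m$, for every pointed space $Y$.
\end{lem}

\begin{proof}
We may assume that $P$ has a single vertex. Let $F_i$ be the subgroup of classes which are null on the $(i-1)$-skeleton. Then $F_1$ is the whole group and $F_{m+1}$ is trivial. The commutator of $f$ and $g$ factors as
$$ P \rightarrow P \wedge P \xrightarrow{f \wedge g} \Omega Y \wedge \Omega Y \rightarrow \Omega Y. $$
Cellular approximation of the diagonal then gives $[F_i,F_j] \subseteq F_{i+j}$.
\end{proof}

\section{Negligible functors}\label{sec:negligible}

\subsection*{Definitions}

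Let $\mc{E}$ be the stable $\infty$-category of reduced finitary functors $\Top_* \rightarrow \Sp_T$. Colimits in $\mc{E}$ are computed pointwise. We write $\Nat(-,-)$ for its mapping spectra, which are $T$-local. For a pointed finite complex $P$, put
$$ \rho_P(Y) = \Sigma^\infty_T \Map_*(P,Y). $$
Then $\rho_P \in \mc{E}$, and the Yoneda lemma gives a natural equivalence
\begin{equation}\label{eq:yoneda}
\Nat(\rho_P, G) \simeq G(P).
\end{equation}

Every $G \in \mc{E}$ has assembly maps $\Sigma^m G(Y) \rightarrow G(\Sigma^m Y)$. We denote their adjoints by
$$ t_m: G \rightarrow \Omega^m G \Sigma^m. $$
These are the maps out of the first term of the usual sequence
$$ G \rightarrow \Omega G \Sigma \rightarrow \Omega^2 G \Sigma^2 \rightarrow \cdots. $$

\begin{defn}
A functor $G \in \mc{E}$ is \emph{negligible} if $U \wedge t_m$ is null in $\mc{E}$ for some $m$. A functor $M \in \mc{E}$ \emph{preserves loops} if the canonical map $\Sigma M(\Omega Y) \rightarrow M(Y)$ is an equivalence for all $Y$.
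\end{defn}

\begin{lem}\label{lem:closure}
If $G$ is negligible, then so are the following functors.
\begin{enumerate}
\item $W \otimes G$, for any $W \in \Sp_T$.
\item $G \circ B$, for any reduced finitary functor $B: \Top_* \rightarrow \Top_*$.
\item The finitary functor given on finite complexes by $X \mapsto \Prim\,[\, I \mapsto G(X^I) \,]$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is clear. For (2), the map $t_m$ for $G \circ B$ factors as
$$ G B \xrightarrow{t_m B} \Omega^m G \Sigma^m B \rightarrow \Omega^m G B \Sigma^m, $$
where the second map comes from the assembly map $\Sigma^m B \rightarrow B\Sigma^m$. So a nullhomotopy of $U \wedge t_m$ for $G$ gives one for $G \circ B$, and this nullhomotopy is natural in $B$.

For (3), take $B = (-)^I$. The nullhomotopy is then natural in $I$, so we may apply $\Prim$, which commutes with $U \wedge -$ and with $\Omega^m$. This gives the required nullhomotopy on finite complexes, and it extends along filtered colimits.
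\end{proof}

\begin{lem}\label{lem:R}
The functor $R$ of (\ref{eq:R}) is negligible.
\end{lem}

\begin{proof}
We first show that $U \wedge R$ is a compact object of $\mc{E}$. By (\ref{eq:yoneda}) we have $\Nat(DV \wedge \rho_P, G) \simeq V \wedge G(P)$, and this preserves colimits in $G$. So $DV \wedge \rho_P$ is compact for every finite $P$. Since $\Sigma^\infty_T = \rho_{S^0}$, it follows that $U \wedge \Sigma^\infty_T$ is compact.

The maps $v^*: \Map_*(V,Y) \rightarrow \Omega^d \Map_*(V,Y)$ define a spectrum $\Phi_v(Y)$, naturally in $Y$, whose zeroth space is
$$ \Omega^\infty \Phi_v(Y) = \colim_i \Map_*(\Sigma^{di}V, Y). $$
Since $v$ is a $T$-equivalence, ($\Phi$1) shows that $\Phi$ takes the map
$$ \Map_*(V,Y) \rightarrow \Omega^\infty \Phi_v(Y) $$
to an equivalence. This map factors naturally through $Q\Map_*(V,Y)$, because its target is naturally an infinite loop space. By ($\Phi$1) and ($\Phi$2), the functor $DV \wedge \Phi$ is therefore a retract of $\rho_V$. Hence $U \wedge \Phi$ is a retract of $DV \wedge \rho_V$. Thus $U \wedge \Phi$ is compact, and so is $U \wedge R$.

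Next, ($\Phi$1) identifies the colimit of the maps $\Omega^m \eta \Sigma^m$, evaluated at $Y$, with the result of applying $\Phi$ to the equivalence
$$ \colim_m \Omega^m \Sigma^m Y \rightarrow \colim_m \Omega^m Q \Sigma^m Y. $$
So $\colim_m \Omega^m R \Sigma^m \simeq 0$. By compactness, the map $U \wedge t_m$ is null for some $m$.
\end{proof}

\begin{lem}\label{lem:orthogonal}
If $M$ preserves loops and $G$ is negligible, then $\Nat(M,G) \simeq 0$.
\end{lem}

\begin{proof}
For any $G' \in \mc{E}$, the adjunction between $\Sigma^m$ and $\Omega^m$ on $\Top_*$ gives an equivalence
$$ \Nat(M, \Omega^m G' \Sigma^m) \simeq \Nat(\Sigma^m M \Omega^m, G'). $$
Under this equivalence, composition with $t_m$ becomes restriction along the canonical map $\Sigma^m M \Omega^m \rightarrow M$. That map is an equivalence, since $M$ preserves loops. So composition with $t_m$ is an equivalence.

Take $G' = U \wedge G$, and choose $m$ so that $t_m$ is null for $G'$. Then
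$$ U \wedge \Nat(M,G) \simeq \Nat(M, G') \simeq 0. $$
As $\Nat(M,G)$ is $T$-local, it vanishes.
\end{proof}

\subsection*{A vanishing theorem}

For a pointed finite complex $X$, the object $\rho_{\Sigma(X^I)}$ is a reduced covariant functor of $I \in \Fin_*$. We define
$$ M_X = \Lin\,[\, I \mapsto \rho_{\Sigma (X^I)} \,] \in \mc{E}. $$
By (\ref{eq:yoneda}), for every $G \in \mc{E}$ we have
\begin{equation}\label{eq:MX}
\Nat(M_X, G) \simeq \Prim\,[\, I \mapsto G(\Sigma (X^I)) \,].
\end{equation}

\begin{prop}\label{prop:loops}
If $X$ is a connected finite complex, then $M_X$ preserves loops.
\end{prop}

\begin{proof}
Fix $Y$, and consider the $\Gamma$-space $A(I) = \Map_*(X^I,Y)$. Then
$$ M_X(Y) \simeq \spec(\Omega A)_T, \qquad M_X(\Omega Y) \simeq \spec(\Omega^2 A)_T. $$
The canonical map $\Sigma M_X(\Omega Y) \rightarrow M_X(Y)$ is the $T$-localization of the first map in Lemma~\ref{lem:exact}(2). Its cofiber is therefore $\spec(\pi_1 A)_T$.

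Now $\pi_1 A(I) = [X^I, \Omega Y]$, and $X^I$ is a connected complex of dimension $\norm{I}\dim X$. By Lemma~\ref{lem:whitehead} and Proposition~\ref{prop:acyclic}, the spectrum $\spec(\pi_1 A)$ is $T$-acyclic.
\end{proof}

\begin{thm}\label{thm:vanishing}
Suppose that $G \in \mc{E}$ is negligible and preserves finite products. Then $G(Z) \simeq 0$ for every connected $H$-space $Z$.
\end{thm}

\begin{proof}
Let $X$ be a connected finite complex. The functor $G \circ \Omega$ is negligible, by Lemma~\ref{lem:closure}(2). Lemma~\ref{lem:orthogonal}, Proposition~\ref{prop:loops} and (\ref{eq:MX}) then give
$$ \Prim\,[\, I \mapsto G(\Omega\Sigma (X^I)) \,] \simeq \Nat(M_X, G \circ \Omega) \simeq 0. $$
Let $e_X: X \rightarrow \Omega\Sigma X$ be the unit. The map $(e_X)^I$ factors, naturally in $I$, as
$$ X^I \rightarrow \Omega\Sigma(X^I) \rightarrow (\Omega \Sigma X)^I. $$
Apply $G$ and then $\Prim$. The middle term becomes zero. Since $G$ preserves products, (\ref{eq:additive}) identifies the composite with $G(e_X)$. Thus $G(e_X)$ is null.

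A connected space $Z$ is the filtered colimit of its connected finite subcomplexes. So the map
$$ U \wedge G(e_Z): U \wedge G(Z) \rightarrow U \wedge G(\Omega\Sigma Z) $$
is a filtered colimit of maps which are zero on homotopy groups, and is itself zero on homotopy groups. If $Z$ is an $H$-space, then $e_Z$ has a retraction \cite{James}. Hence $U \wedge G(Z) \simeq 0$, and so $G(Z) \simeq 0$.
\end{proof}

\section{The comparison map on $H$-spaces}\label{sec:main}

\begin{thm}\label{thm:main}
Let $Z$ be a connected $H$-space. For every $T$-local spectrum $W$, the comparison map
$$ c_W: W \otimes \Phi(Z) \rightarrow \TAQ^c(Z;W) $$
is an equivalence.
\end{thm}

\begin{proof}
Let $G \in \mc{E}$ be the fiber of $c_W$. On finite complexes we have
\begin{equation}\label{eq:fiber}
G(X) \simeq \Prim\,[\, I \mapsto W \otimes R(X^I) \,].
\end{equation}
So $G$ is negligible, by Lemmas~\ref{lem:R} and \ref{lem:closure}.

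For finite $X$ and $X'$, the augmented algebra $S_T^{(X \times X')_+}$ is the coproduct of $S_T^{X_+}$ and $S_T^{X'_+}$. Hence $\LL(X \times X') \simeq \LL(X) \vee \LL(X')$. Passing to filtered colimits, we see that $\TAQ^c(-;W)$ preserves finite products. The same holds for $W \otimes \Phi$, and therefore for $G$. The result now follows from Theorem~\ref{thm:vanishing}.
\end{proof}

\begin{cor}\label{cor:finite}
Let $X$ be a connected finite complex. Suppose that $X$ is an $H$-space, or that $X$ is nilpotent and $X_{(p)}$ is an $H$-space. Then $X$ is good. In particular, $\Phi(X)$ is $T$-locally dualizable, and the maps
$$ \Phi(X) \rightarrow \TAQ_{S_T}(S_T^{X_+}), \qquad \Phi_K(X) \rightarrow \TAQ_{S_K}(S_K^{X_+}) $$
are equivalences.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} and Lemma~\ref{lem:dualizable}, it remains only to prove that $X$ is good in the $p$-local case. Let $G$ be the fiber of $c_W$. Let $G'$ be the functor defined on all pointed spaces by the right-hand side of (\ref{eq:fiber}). There is a natural map $G \rightarrow G'$, which is an equivalence on finite complexes.

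Both $\Phi$ and $\Sigma^\infty_T$ invert the $p$-localization maps $X^I \rightarrow (X_{(p)})^I$. So the composite $G(X) \simeq G'(X) \rightarrow G'(X_{(p)})$ is an equivalence. It factors through $G(X_{(p)})$, which vanishes by Theorem~\ref{thm:main}.
\end{proof}

Since $\Phi(Y) \simeq \Sigma\Phi(\Omega_0 Y)$, where $\Omega_0 Y$ is the identity component of $\Omega Y$, we also obtain a formula which requires no hypothesis at all.

\begin{cor}\label{cor:loops}
For every pointed space $Y$ there are natural equivalences
$$ \Phi(Y) \simeq \Sigma \TAQ^c(\Omega_0 Y; S_T), \qquad \Phi_K(Y) \simeq \Sigma \TAQ^c(\Omega_0 Y; S_K). $$
\end{cor}

\begin{rmk}
Theorem~\ref{thm:main} applies to $QX$ for every connected $X$. This is a continuous form of the statement hoped for in the final remark of \cite[Sec.~6]{BR}. For an infinite complex $Z$ we make no claim about the cohomology of $S_K^{Z_+}$ regarded as an algebra without its topology.
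\end{rmk}

\section{The comparison map on homogeneous spaces}\label{sec:homogeneous}

\subsection*{Eilenberg-Moore fibrations}

Let $F \rightarrow E \rightarrow B$ be a fiber sequence of connected finite complexes. We call it \emph{Eilenberg-Moore} if the map
\begin{equation}\label{eq:EM}
S \wedge_{S^{B_+}} S^{E_+} \rightarrow S^{F_+}
\end{equation}
is a $K$-equivalence.

We study this condition using local systems of spectra on $B$. Since $B$ is finite, the constant local system $S_B$ is compact, and the functor $\Gamma = \Hom(S_B,-)$ of global sections preserves colimits. For a local system $\mc{M}$, define $\mc{M}'$ by the cofiber sequence
$$ S_B \wedge_{S^{B_+}} \Gamma(\mc{M}) \rightarrow \mc{M} \rightarrow \mc{M}'. $$
Then $\Gamma(\mc{M}') \simeq 0$, and $\mc{M} \mapsto \mc{M}'$ is the localization which kills the constant local systems. It is exact, and it commutes with smashing with a spectrum.

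Let $\mc{F}$ be the local system of cochains on the fibers of $E \rightarrow B$. It has fiber $S^{F_+}$ and global sections $S^{E_+}$. So the fiber of $\mc{F}'$ at the basepoint is the cofiber of (\ref{eq:EM}). Consider the ring spectrum
$$ \Lambda = \End(\mc{F}') \simeq \Hom(\mc{F},\mc{F}') \simeq \Gamma(D\mc{F} \wedge \mc{F}'). $$
For any spectrum $C$ we have
\begin{equation}\label{eq:Lambda}
C \wedge \mc{F}' \simeq 0 \quad \Longleftrightarrow \quad C \wedge \Lambda \simeq 0.
\end{equation}
The forward implication follows from the last formula for $\Lambda$. The reverse implication holds because the fibers of $\mc{F}'$ are $\Lambda$-modules.

The next result is a telescopic version of the two-out-of-three principle of \cite[Sec.~8]{BRsurvey}.

\begin{prop}\label{prop:twoofthree}
If $F \rightarrow E \rightarrow B$ is Eilenberg-Moore and two of the three spaces are good, then so is the third.
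\end{prop}

\begin{proof}
By (\ref{eq:Lambda}), the ring spectrum $\Lambda$ is $K$-acyclic. A ring spectrum is $K$-acyclic if and only if it is $T$-acyclic; this consequence of the nilpotence theorem is \cite[Lem.~2.3]{LMMT}. Using (\ref{eq:Lambda}) again, we find that (\ref{eq:EM}) is a $T$-equivalence. Thus
$$ S_T^{B_+} \rightarrow S_T^{E_+} \rightarrow S_T^{F_+} $$
is a cofiber sequence of augmented commutative algebras in $\Sp_T$. It follows that $\LL(B) \rightarrow \LL(E) \rightarrow \LL(F)$ is a cofiber sequence. By ($\Phi$1), the comparison maps $c_W$ for $F$, $E$ and $B$ then form a map of fiber sequences.
\end{proof}

\begin{lem}\label{lem:criteria}
The sequence $F \rightarrow E \rightarrow B$ is Eilenberg-Moore in each of the following cases.
\begin{enumerate}
\item The restriction $K^*E \rightarrow K^*F$ is surjective.
\item It is a $K$-orientable spherical fibration.
\item The group $\pi_1 B$ acts trivially on $H^*(F;\FF_p)$, and $h$ is larger than a bound which depends only on $p$ and the fibration.
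\end{enumerate}
\end{lem}

\begin{proof}
We must show that $(K \wedge \mc{F})' \simeq 0$.

In case (1), choose classes in $K^*E = \pi_{-*}\Gamma(K \wedge \mc{F})$ which restrict to a basis of $K^*F$. They define an equivalence from a constant local system to $K \wedge \mc{F}$.

In case (2), the cofiber of the unit $S_B \rightarrow \mc{F}$ is a local system of spheres. A Thom class shows that it becomes constant after smashing with $K$. So $K \wedge \mc{F}$ is an extension of two constant local systems.

In case (3), the Postnikov filtration of $H\FF_p \wedge \mc{F}$ is finite and has constant layers. By (\ref{eq:Lambda}), we have $H\FF_p \wedge \Lambda \simeq 0$. Writing $\Lambda$ as a filtered colimit of finite spectra, we may factor its unit as
$$ S \xrightarrow{u} \Lambda_0 \rightarrow \Lambda, $$
where $\Lambda_0$ is finite and $u$ is zero in mod $p$ homology. None of this depends on $h$. For large $h$, the Atiyah-Hirzebruch spectral sequences for the $K$-homology of $\Lambda_0$ and of the cofiber of $u$ collapse, for degree reasons. A count of dimensions then shows that $u$ is zero in $K$-homology. So the unit of the ring $K_*\Lambda$ is zero, and (\ref{eq:Lambda}) applies.
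\end{proof}

\subsection*{Principal bundles}

\begin{thm}\label{thm:principal}
Let $H$ be a compact connected Lie group, and let $P \rightarrow B$ be a principal $H$-bundle over a connected finite complex. Suppose that $H_*(H;\ZZ)$ has no $p$-torsion, or that $h$ is sufficiently large, depending on $p$ and the bundle. Then $P$ is good if and only if $B$ is good.
\end{thm}

\begin{proof}
The group $H$ is good, by Theorem~\ref{thm:main}. Since $H$ is connected, $\pi_1 B$ acts trivially on $H^*(H;\FF_p)$. The statement for large $h$ therefore follows from Lemma~\ref{lem:criteria}(3) and Proposition~\ref{prop:twoofthree}.

A principal circle bundle is $K$-orientable. So Lemma~\ref{lem:criteria}(2) and induction on the rank prove the theorem, at all heights, when $H$ is a torus.

Now suppose that $H$ has no $p$-torsion, and let $\TT \subseteq H$ be a maximal torus. By the case of a torus, $H/\TT$ is good, and $P$ is good if and only if $P/\TT$ is good. By a theorem of Borel \cite{Borel}, the absence of $p$-torsion implies that
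$$ H^*(B\TT;\FF_p) \rightarrow H^*(H/\TT;\FF_p) $$
is surjective. Both spaces have cells only in even dimensions, so $K^*(B\TT) \rightarrow K^*(H/\TT)$ is also surjective. This map factors through $K^*(P/\TT)$. By Lemma~\ref{lem:criteria}(1), the sequence $H/\TT \rightarrow P/\TT \rightarrow B$ is Eilenberg-Moore. Hence $P/\TT$ is good if and only if $B$ is good.
\end{proof}

\begin{cor}\label{cor:homogeneous}
Let $G$ and $H$ be compact connected Lie groups, and let $H$ act smoothly and freely on $G$, for instance as a closed subgroup. Then $\Phi(G/H)$ is $T$-locally dualizable. The space $G/H$ is good at all heights if $H_*(H;\ZZ)$ has no $p$-torsion, and at all sufficiently large heights in any case.
\end{cor}

\begin{proof}
The first claim follows from Corollary~\ref{cor:finite} and the fiber sequence
$$ \Phi(H) \rightarrow \Phi(G) \rightarrow \Phi(G/H). $$
The others follow from Theorems~\ref{thm:main} and \ref{thm:principal}.
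\end{proof}

At every prime and height, this covers the flag manifolds $G/\TT$, and the complex and quaternionic Stiefel manifolds and Grassmannians. It also covers the odd spheres $U(k+1)/U(k)$, which is the theorem of \cite{BR}. Even spheres follow by applying Lemma~\ref{lem:criteria}(1) to the bundle
$$ SO(2k)/U(k) \rightarrow SO(2k+1)/U(k) \rightarrow S^{2k}, $$
all of whose terms have only even cells. By Lemma~\ref{lem:criteria}(2), any iterated $K$-orientable spherical fibration with connected fibers is then good. This includes the connected real Stiefel manifolds, since they are iterated sphere bundles of stably trivial vector bundles.

\section{An obstruction, and counterexamples}\label{sec:counter}

In this section we write $Y^\vee = \Hom(Y, S_K)$.

\subsection*{Moving the basepoint}

Let $X$ be a connected pointed space, and let $\mc{M}$ be a local system of spectra on $X$. The $K$-homology of the fiber of $\mc{M}$ at the basepoint is a module over $K_*\Omega X$. We call $\mc{M}$ \emph{locally nilpotent} if each homogeneous element of the augmentation ideal of $K_*\Omega X$ acts locally nilpotently on this module.

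Constant local systems are locally nilpotent. The class of locally nilpotent systems is closed under shifts, cofibers and sums, and hence under colimits. It is also closed under $K$-equivalences and under pullback along maps of spaces.

Letting the basepoint vary gives a functor $X \rightarrow \Top_*$, $x \mapsto (X,x)$. Any functor from pointed spaces to spectra therefore defines a local system on $X$.

\begin{prop}\label{prop:obstruction}
Let $X$ be a connected finite complex. Suppose that $\Phi_K(X)$ is $K$-locally dualizable and that (\ref{eq:BR}) is an equivalence. Then the local system $x \mapsto \Phi_K(X,x)^\vee$ is locally nilpotent.
\end{prop}

\begin{proof}
For fixed $I \in \Fin_*$, the unpointed space underlying $(X,x)^I$ does not depend on $x$. Its reduced cochains thus form the fiber of a map between two constant local systems. By (\ref{eq:L}), the local system $x \mapsto \LL(X,x)$ is locally nilpotent.

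The comparison map is adjoint to a map of local systems
$$ \LL(X,x) \rightarrow \Phi_K(X,x)^\vee, $$
and it suffices to show that this is a $K$-equivalence. Since $\Phi_K(X)$ is dualizable, the dual of this map is (\ref{eq:BR}). So its cofiber $C$ satisfies $C^\vee \simeq 0$.

By Gross-Hopkins duality \cite[Sec.~10]{HoveyStrickland}, there is an invertible $K$-local spectrum $\widehat{I}$ such that $\Hom(C, \widehat{I})$ is the Brown-Comenetz dual of the $h$th monochromatic layer of $C$. As $\widehat{I}$ is invertible, $C^\vee \simeq 0$ implies $\Hom(C,\widehat{I}) \simeq 0$. So that monochromatic layer vanishes, and $C$ is $K$-acyclic.
\end{proof}

\begin{lem}\label{lem:split}
For all sufficiently large $q$, the map $\eta^\vee: (\Sigma^\infty S^q)^\vee \rightarrow \Phi_K(S^q)^\vee$ is injective on $K$-homology.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:R}, there is an $m$ such that $U \wedge t_m$ is null for $R$. The maps $t_m$ commute with the connecting map $\delta: \Sigma^\infty_T \rightarrow \Sigma R$ of (\ref{eq:R}), and $t_m$ is an equivalence for $\Sigma^\infty_T$. So $U \wedge \delta$ is null on every $m$-fold suspension. For $q \ge m$, the map $U \wedge \eta$ therefore has a section on $S^q$. Hence $DU \wedge \eta^\vee$ has a retraction, and the lemma follows from the K\"unneth isomorphism.
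\end{proof}

\subsection*{Real Grassmannians}

For $q, b \ge 2$, consider the simply connected homogeneous spaces
$$ E_{q,b} = \frac{SO(q+b+1)}{SO(q) \times SO(b)}, \qquad B_{q,b} = \frac{SO(q+b+1)}{SO(q+1) \times SO(b)}. $$
Thus $B_{q,b}$ is an oriented Grassmannian, and $E_{q,b}$ is the unit sphere bundle of its tautological $(q+1)$-plane bundle. By Corollary~\ref{cor:homogeneous}, the value of $\Phi$ on each of them is dualizable.

\begin{thm}\label{thm:counter}
Let $p = 2$ and $h \ge 1$. For all sufficiently large $q$ and $b$, the comparison map (\ref{eq:BR}) fails to be an equivalence for at least one of $E_{q,b}$ and $B_{q,b}$.
\end{thm}

\begin{proof}
Put $n = 2^{h+1}-2$. Take $q, b > n+1$, with $q$ large enough for Lemma~\ref{lem:split}. Write $\pi: E \rightarrow B$ for the sphere bundle $E_{q,b} \rightarrow B_{q,b}$, and suppose that (\ref{eq:BR}) is an equivalence for both spaces.

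Let $\xi$ be the tautological $q$-plane bundle on $E$. The fiber of $\pi$ through a point $e$, pointed at $e$, is the one-point compactification $S^{\xi_e}$. So there is a fiber sequence of local systems on $E$,
$$ \Phi_K(B,\pi(e))^\vee \rightarrow \Phi_K(E,e)^\vee \rightarrow \Phi_K(S^{\xi_e})^\vee. $$
The first two terms are locally nilpotent, by Proposition~\ref{prop:obstruction}. Hence so is the third. By Lemma~\ref{lem:split} and the naturality of $\eta$, the local system $S^{-\xi}$ is locally nilpotent. The $K$-homology of its fiber has rank one over $K_*$. So the augmentation ideal of $K_*\Omega E$ acts on it by zero.

Let $Y = \RR P^n$. Let $\zeta$ be the oriented $q$-plane bundle on $\Sigma Y$ whose clutching function is the reflection map
$$ \RR P^n \rightarrow SO(n+1) \subseteq SO(q). $$
The composite $\RR P^n \rightarrow SO(n+1) \rightarrow S^n$ collapses onto the top cell, so $w_{n+1}(\zeta) \ne 0$. The fiber of the map $E \rightarrow BSO(q)$ classifying $\xi$ is the $(b-1)$-connected Stiefel manifold $SO(q+b+1)/SO(b)$. Hence $\zeta \cong f^*\xi$ for some map $f: \Sigma Y \rightarrow E$.

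We compute the rank of the $K$-homology of the Thom spectrum $(\Sigma Y)^{-\zeta}$ in two ways. First, this spectrum is the cofiber of a map $Y \wedge S^{-q} \rightarrow S^{-q}$. On $K$-homology this map is, up to sign, the action of $\widetilde{K}_*Y$ through the adjoint $Y \rightarrow \Omega E$ of $f$. It is therefore zero. Since $n < 2^{h+1}-1$, the Atiyah-Hirzebruch spectral sequence for $\widetilde{K}_*Y$ collapses. Thus $K_*(\Sigma Y)^{-\zeta}$ has rank $n+1$, which is the total dimension of the mod $2$ homology of $(\Sigma Y)^{-\zeta}$.

Second, let $\tau$ be the mod $2$ Thom class of $-\zeta$, and let $Q_h$ be the Milnor primitive, which has degree $n+1$. By the splitting principle,
$$ Q_h \tau = s_{n+1}(\zeta)\,\tau, $$
where $s_{n+1}$ is the Newton power sum in the Stiefel-Whitney classes. Products vanish in the cohomology of a suspension, and $n+1$ is odd. So $s_{n+1}(\zeta) = w_{n+1}(\zeta) \ne 0$. The first differential of the Atiyah-Hirzebruch spectral sequence for $K$ is given by $Q_h$, so it is nonzero on $(\Sigma Y)^{-\zeta}$. The rank of $K_*(\Sigma Y)^{-\zeta}$ is therefore less than $n+1$. This is a contradiction.
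\end{proof}

\begin{rmk}\label{rmk:open}
Theorem~\ref{thm:counter} shows that the hypotheses in Corollary~\ref{cor:homogeneous} cannot simply be dropped. Lemma~\ref{lem:dualizable} and Proposition~\ref{prop:obstruction} give two necessary conditions for a connected finite complex $X$ to be good: $\Phi(X)$ must be dualizable, and $\Phi_K(X,-)^\vee$ must be locally nilpotent. We have not been able to decide whether, for simply connected $X$, these conditions are also sufficient.
\end{rmk}

\end{document}
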